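\documentclass[a4paper,reqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{oss}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The Liouville equation in higher dimensions]{Small mass regularity and concentration properties for the Liouville equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $-\Delta u=he^u$ in dimension $n\geq 3$, where the exponential nonlinearity is supercritical. We show that the regularity criterion of Brezis and Merle remains true: a smooth or stationary solution with small mass $\int he^u$ is bounded above in the interior. Nothing is assumed on the size of its Dirichlet energy or on its boundary values. This yields a concentration-compactness principle in every dimension under the sole bound $\int e^{u_k}\leq C$. The blow-up set is $(n-2)$-rectifiable with finite measure and, when the solutions tend to $-\infty$ away from it, it has bounded mean curvature in the viscosity sense. In contrast with the planar and the $n$-Laplacian cases, the concentrated mass is not quantized.
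\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the equation
\begin{equation}\label{eq}
-\Delta u=h(x)e^u\quad\hbox{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain and $h$ is a positive Lipschitz function. For $n=2$ this is the Liouville equation, which prescribes the Gauss curvature of a conformal metric. For $n=3$ it is Emden's equation for a self-gravitating isothermal gas with density $he^u$. In both problems the quantity under control is the total mass. One is thus led to consider sequences with
\begin{equation}\label{seq}
-\Delta u_k=h_ke^{u_k}\ \hbox{ in }\Omega,\qquad \sup_k\int_\Omega e^{u_k}<+\infty,\qquad a\leq h_k\leq b,\quad |\nabla h_k|\leq b,
\end{equation}
for some $0<a\leq b$. In the plane their behavior was described by Brezis and Merle \cite{BM}.

\medskip
{\bf Concentration-Compactness Principle ($n=2$):} {\it Along a subsequence, one of the following occurs:
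\begin{enumerate}
\item[(i)] $u_k$ is locally bounded;
\item[(ii)] $u_k\to-\infty$ locally uniformly outside a finite, possibly empty, set $\mathcal S$, and $h_ke^{u_k}\rightharpoonup\sum_{p\in\mathcal S}\beta_p\delta_p$ with $\beta_p\geq4\pi$.
\end{enumerate}}

\medskip
Li and Shafrir \cite{LS} then proved that $\beta_p\in 8\pi\mathbb N$. There are two ways to carry this theory to higher dimensions. The first replaces $\Delta$ by the $n$-Laplacian, for which the mass is still invariant under scaling. Here the planar picture persists. The concentration-compactness principle is due to Aguilar and Peral \cite{AP}, the entire solutions of finite mass were classified by Esposito \cite{Esp}, and quantization was established by Esposito and Lucia \cite{EL1}. Sharp blow-up profiles and degree formulas have followed \cite{EL2,ATW}. The paper \cite{EL1} is our starting point: we ask what remains of its conclusions along the second way, in which the operator is left unchanged.

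\medskip
The difficulty appears at the very first step. Both \cite{BM} and \cite{AP} rest on the fact that a solution with small mass is bounded above, and they obtain it from the exponential integrability of potentials of $L^1$ functions. When $n\geq 3$ the Newtonian potential of an $L^1$ function is only in weak $L^{n/(n-2)}$. The known substitutes rely on a monotonicity formula, in the spirit of Pacard \cite{Pac}, and therefore on the Dirichlet energy. Recall that a weak solution $u\in W^{1,2}_{loc}(\Omega)$ of \eqref{eq}, with $e^u\in L^1_{loc}(\Omega)$, is called \emph{stationary} if
\begin{equation}\label{stat}
\int_\Omega\Big(\frac12|\nabla u|^2\dv X-\langle DX\,\nabla u,\nabla u\rangle\Big)=\int_\Omega e^u\dv(hX)\qquad\forall\,X\in C^1_c(\Omega,\R^n).
\end{equation}
Every classical solution is stationary. For $n=3$ and $h\equiv1$, Da Lio \cite{DaL} proved that the singular set of a stationary solution has dimension at most one, and Da Lio and Hyder \cite{DH} studied sequences of such solutions in the energy space. Stable solutions were treated by K.~Wang \cite{Wan}, and the blow-up locus for power nonlinearities with bounded energy by Wang and Wei \cite{WW}.

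However, \eqref{seq} gives no bound on the energy. The planar bubbles
$$u_k(x)=\log\frac{8k^2}{(1+k^2(x_1^2+x_2^2))^2},$$
seen as functions on $\R^n$, have locally bounded mass while their energy grows like $\log k$. In fact a $W^{1,2}$ bound prevents any concentration of mass. Moreover, a criterion involving only the $L^1$ norm of the right hand side is false for other supercritical equations. For $-\Delta u=u^5$ in $\R^4$, the three-dimensional bubbles blow up while $u^5\to0$ in $L^1_{loc}$.

\medskip
Our first main result shows that for the Liouville equation the mass alone decides.

\begin{thm}\label{main1}
Let $n\geq3$. There exist $\epsilon_0,C>0$, depending only on $n$, with the following property. If $u$ is a stationary solution of \eqref{eq} in $B_R$, with $|\nabla\log h|\leq 1/R$ and
$$R^{2-n}\int_{B_R}he^u\leq\epsilon_0,$$
then $u\in C^2(B_{R/2})$ and
$$\sup_{B_{R/2}}he^u\leq \frac{C}{R^n}\int_{B_R}he^u.$$
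\end{thm}

To our knowledge this is new for every $n\geq3$, even for smooth solutions and $h\equiv1$. It implies that the singular set of a stationary solution is $\HH^{n-2}$-negligible in every dimension (Corollary \ref{partial}).

The second main result is the higher-dimensional form of the principle above. The blow-up set of a sequence $u_k$ is
$$\mathcal S=\Big\{p\in\Omega:\ \limsup_{k\to+\infty}\ \operatorname*{ess\,sup}_{B_r(p)}u_k=+\infty\ \hbox{ for all small }r>0\Big\}.$$
For a symmetric matrix $N$ we write $\tr_{m}N$ for the sum of its $m$ smallest eigenvalues.

\begin{thm}\label{main2}
Let $n\geq3$ and let $u_k$ be stationary solutions satisfying \eqref{seq}. Up to a subsequence, $h_ke^{u_k}\rightharpoonup\mu$ as measures, the set $\mathcal S$ is closed in $\Omega$ and countably $(n-2)$-rectifiable, and
\begin{equation}\label{dens}
\HH^{n-2}(\mathcal S)\leq C\mu(\Omega),\qquad \mu(\overline{B_r(p)})\geq\epsilon_0r^{n-2}
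\end{equation}
for all $p\in\mathcal S$ and $r<\min\{a/b,\dist(p,\partial\Omega)\}$. Moreover, one of the following occurs:
\begin{enumerate}
\item[(i)] $u_k$ converges in $C^1_{loc}(\Omega\setminus\mathcal S)$;
\item[(ii)] $u_k\to-\infty$ locally uniformly in $\Omega\setminus\mathcal S$, and $\mathcal S$ is the support of $\mu$.
\end{enumerate}
In case {\rm(ii)} we have $\HH^{n-2}(\mathcal S\cap B_r(p))\geq cr^{n-2}$ for $p\in\mathcal S$ and $r<\frac12\dist(p,\partial\Omega)$, and
\begin{equation}\label{MP}
\tr_{n-2}D^2\psi(p)\leq\frac{2n}{\dist(p,\partial\Omega)}\,|\nabla\psi(p)|
\end{equation}
whenever $\psi\in C^2$ and $\psi|_{\mathcal S}$ has a local maximum at $p$. If $u_k-c_k$ is bounded in $L^1_{loc}(\Omega)$ for some constants $c_k$, the right hand side of \eqref{MP} can be replaced by $0$. The constants $c,C>0$ depend only on $n$.
\end{thm}

Property \eqref{MP} says that $\mathcal S$ has locally bounded mean curvature in the viscosity sense of White \cite{Whi}. With $0$ on the right, it says that $\mathcal S$ is minimal. Thus the blow-up points of the planar theory become varieties of codimension exactly two. The quantization property of \cite{LS,EL1}, on the other hand, is lost.

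\begin{thm}\label{main3}
There exists $\theta_0<8\pi$ with the following property. For every $n\geq3$ and $\theta\in(\theta_0,8\pi)$ there are smooth solutions of $-\Delta u_k=e^{u_k}$ in $\R^n$ such that $u_k\to-\infty$ locally uniformly outside $\Pi=\{x_1=x_2=0\}$ and $e^{u_k}\rightharpoonup\theta\,\HH^{n-2}|_\Pi$.
\end{thm}

The heart of the proof of Theorem \ref{main1} is an estimate of the energy in terms of the mass. If the mass is small, the balls in which its scaled density is not small form a set of small $(n-2)$-dimensional content. We show that these balls carry essentially all the energy. We then attach to each of them a vector field adapted to the monotonicity formula, and use the sum of these fields as a barrier in \eqref{stat}. Geometrically, a minimal variety of codimension two cannot fit in a set of small content. The stress tensor in \eqref{stat} has a negative eigenvalue, so that no pointwise maximum principle is available. Positivity is recovered by writing it as a double integral against the mass.

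\medskip
Section \ref{sec:stress} collects the properties of the stress identity, and Section \ref{sec:small} deals with solutions of small energy. Theorem \ref{main1} is proved in Section \ref{sec:general}, Theorem \ref{main2} in Section \ref{sec:blow}, and Theorem \ref{main3} in Section \ref{sec:fail}. A measure-theoretic lemma is postponed to the appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The stress identity}\label{sec:stress}

From now on $n\geq3$, and we set $m=n-2$, $\sigma=|\mathbb S^{n-1}|$ and $\Gamma(z)=(m\sigma)^{-1}|z|^{-m}$. In Sections \ref{sec:stress}--\ref{sec:general} all measures are nonnegative, finite, compactly supported and absolutely continuous. For such a measure $\mu=f\,dx$ we denote by $\mu_A$ its restriction to a set $A$, by $v=\Gamma*\mu$ its potential, and by
$$\E(\mu)=\int_{\R^n}|\nabla v|^2=\iint\Gamma(x-y)\,d\mu(x)\,d\mu(y)$$
its energy. Let $M(x,r)=r^{-m}\mu(B_r(x))$. The mean value of $v$ on $\partial B_r(x)$ is
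\begin{equation}\label{mean}
\bar v(x,r)=\frac1\sigma\int_r^\infty M(x,s)\,\frac{ds}{s},
\end{equation}
and $\bar v(x,r)\to v(x)$ as $r\to0$. Since $|y-z|\geq|x-z|/2$ for $y\in B_r(x)$ and $z\notin B_{2r}(x)$, we have
\begin{equation}\label{far}
\Gamma*\mu_{\R^n\setminus B_{2r}(x)}\leq2^m\,\bar v(x,2r)\quad\hbox{in }B_r(x).
\end{equation}
We also use the maximal function $f^*(x)=\sup_r r^{-n}\mu(B_r(x))$. As $M(x,s)\leq s^2f^*(x)$, formula \eqref{mean} gives
\begin{equation}\label{max}
M(x,\rho)\leq1\quad\hbox{and}\quad v(x)\leq\bar v(x,\rho)+\frac1{2\sigma}\qquad\hbox{whenever }\rho^2f^*(x)\leq1.
\end{equation}

\begin{lm}\label{loc}
Let $w\in W^{1,2}(B_{2r}(x))$ satisfy $-\Delta w=g\geq0$ with $g\in L^1_{loc}$. If $0\leq\nu\leq g1_{B_r(x)}$, then $\E(\nu)\leq C\int_{B_{2r}(x)}|\nabla w|^2$ with $C=C(n)$.
\end{lm}
\begin{proof}
By monotone convergence we may assume that $\nu$ has bounded density, so that $v=\Gamma*\nu$ is $C^1$. Let $\chi$ be a standard cut-off function between $B_r(x)$ and $B_{2r}(x)$. Hardy's inequality gives $\|\nabla(\chi v)\|_2\leq C\|\nabla v\|_2$. Hence
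$$\E(\nu)\leq\int\chi vg=\int\nabla(\chi v)\cdot\nabla w\leq C\,\E(\nu)^{1/2}\|\nabla w\|_{L^2(B_{2r}(x))}.\qedhere$$
\end{proof}

If $\E(\mu)<\infty$ and $X$ is a Lipschitz vector field on the support of $\mu$, define
\begin{equation}\label{pair}
Q_\mu(X)=\frac m2\iint\Gamma(x-y)\,\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,d\mu(x)\,d\mu(y).
\end{equation}
When $X$ is Lipschitz on $\R^n$ we also have
\begin{equation}\label{local}
Q_\mu(X)=\int_{\R^n}\Big(\frac12|\nabla v|^2\dv X-\langle DX\,\nabla v,\nabla v\rangle\Big).
\end{equation}
Indeed, for smooth $f$ both expressions equal $-\int X\cdot\nabla v\,d\mu$: the second by integration by parts, and the first by symmetrization in $x$ and $y$, as in the weak vorticity formulation of Euler's equations \cite{Sch}. The general case follows by mollifying $f$ with a radial kernel. Dominated convergence applies in \eqref{pair} because the mollifications of $\Gamma$ lie below $\Gamma$.

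Comparing the two formulas on linear fields, we get $Q_\mu(Nx)=\tr(NT)$ for every symmetric matrix $N$, where the symmetric matrix $T$ satisfies $T\geq0$ by \eqref{pair}, $T\leq\frac12\E(\mu)I$ by \eqref{local}, and $\tr T=\frac m2\E(\mu)$. Consequently
\begin{equation}\label{linear}
Q_\mu(x)=\frac m2\,\E(\mu),\qquad Q_\mu(Nx)\geq\frac12\,(\tr_mN)\,\E(\mu).
\end{equation}

\medskip
Let now $u$ be a stationary solution and $B\Subset\Omega$ a ball. The \emph{pair of $u$ on $B$} is
$$\mu=f\,dx=he^u1_B\,dx,\qquad W=H+\log h,\qquad\hbox{where } H=u-v,\quad v=\Gamma*\mu.$$
By Lemma \ref{loc} and a covering argument, $\E(\mu)<\infty$. The function $H$ is harmonic in $B$, and $f=e^{v+W}$ there. If we insert $u=v+H$ in the left hand side of \eqref{stat}, the terms quadratic in $H$ integrate to zero and the mixed ones to $\int\Delta v\,X\cdot\nabla H$. Therefore
\begin{equation}\label{S}
Q_\mu(X)=\int\big(\dv X+X\cdot\nabla W\big)\,d\mu ,
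\end{equation}
and by approximation this holds for all Lipschitz $X$ with compact support in $B$. Finally, if $B_r(x)\subset B$, the mean value property of $H\leq u$ and Jensen's inequality give
\begin{equation}\label{Wup}
W(x)\leq\log\frac{\mu(B)}{|B_r|}+r\|\nabla\log h\|_\infty .
\end{equation}

The next lemma allows us to localize \eqref{S} to the superlevel sets of a function $\varphi$. The point is that the main term produced by the cut-off has a favorable sign.

\begin{lm}\label{IMS}
Let $\mu$ have finite energy and support in a closed ball $\overline B$, and let $\varphi\in C^2(\overline B)$ satisfy $\|\nabla\varphi\|_{C^{0,1/2}(\overline B)}\leq A$. For $s<t\leq s+1$ set
$$\vartheta=t-s,\qquad\zeta=\min\Big\{1,\frac{(\varphi-s)^+}{\vartheta}\Big\},\qquad \mathcal R(s)=\iint\limits_{\max\{\varphi(x),\varphi(y)\}>s}|x-y|^{\frac12}\,\Gamma(x-y)\,d\mu\,d\mu .$$
Then, with $C$ depending only on $n$, $A$ and the radius of $B$,
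\begin{equation}\label{IMS1}
Q_\mu(\zeta^2\nabla\varphi)\geq Q_{\zeta\mu}(\nabla\varphi)-C\vartheta^{-1}\mathcal R(s),\qquad\int\zeta^2v\,d\mu\leq\E(\zeta\mu)+C\vartheta^{-2}\mathcal R(s).
\end{equation}
Furthermore, let $t_0<t_1\leq t_0+1$ and $\beta\geq0$, and suppose that
\begin{equation}\label{IMS2}
\E(\zeta\mu)\leq C_0\vartheta^{-2}\big(\beta+\mathcal R(s)\big)\qquad\hbox{for all }t_0\leq s<t\leq t_1.
\end{equation}
Then $\E(\mu_{\{\varphi>t_1\}})\leq C(\beta+\mu(B)^2)$, where $C$ depends also on $C_0$ and $t_1-t_0$.
\end{lm}
\begin{proof}
Write $z=x-y$, $X=\zeta^2\nabla\varphi$, and use subscripts for the values at $x$ and $y$. We have
$$(X_x-X_y)\cdot z-\zeta_x\zeta_y(\nabla\varphi_x-\nabla\varphi_y)\cdot z=(\zeta_x-\zeta_y)(\zeta_x\nabla\varphi_x+\zeta_y\nabla\varphi_y)\cdot z.$$
Both $\nabla\varphi_x\cdot z$ and $\nabla\varphi_y\cdot z$ differ from $\varphi_x-\varphi_y$ by at most $A|z|^{3/2}$. Since $|\zeta_x-\zeta_y|\leq A|z|/\vartheta$, the right hand side is at least
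$$(\zeta_x^2-\zeta_y^2)(\varphi_x-\varphi_y)-2A^2\vartheta^{-1}|z|^{5/2}\geq-2A^2\vartheta^{-1}|z|^{5/2},$$
because $\zeta$ is a nondecreasing function of $\varphi$. It vanishes if $\varphi_x,\varphi_y\leq s$. In view of \eqref{pair}, this proves the first inequality in \eqref{IMS1}. The second follows from $\frac12(\zeta_x^2+\zeta_y^2)=\zeta_x\zeta_y+\frac12(\zeta_x-\zeta_y)^2$.

\medskip
Let $F(t)=\E(\mu_{\{\varphi>t\}})$, a bounded function. Given $t_0\leq s'<t\leq t_1$, apply \eqref{IMS2} with $s=(s'+t)/2$. Set $\rho=c\vartheta^4$, with $c$ so small that $Ac\leq1$ and $C_0c^{1/2}\leq\frac12$. If $|x-y|<\rho$ and $\varphi>s$ at one of the two points, then $\varphi>s'$ at both. Hence $\mathcal R(s)\leq\rho^{1/2}F(s')+C\rho^{-m}\mu(B)^2$, and so
$$F(t)\leq\E(\zeta\mu)\leq\frac12F(s')+\frac{C(\beta+\mu(B)^2)}{(t-s')^{4m+2}}.$$
The standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gia} removes the term $\frac12F(s')$.
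\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of small energy}\label{sec:small}

We begin with a monotonicity formula of the type used in \cite{DaL}. It is written for $v$ rather than for $u$, since the energy of the harmonic part $H$ may be much larger than that of $v$.

\begin{lm}\label{mono}
Let $(\mu,W)$ be the pair of a stationary solution on a ball containing $B_R(x)$, and assume that $|\nabla W|\leq\Xi$ in $B_R(x)$. Set $M(r)=M(x,r)$ and
$$D(r)=r^{-m}\int_{B_r(x)}|\nabla v|^2,\qquad\lambda(r)=\bar v(x,r)+W(x)+2\log r,\qquad\Phi=\frac12D-M+2\sigma\lambda.$$
Then for $0<r\leq R$
\begin{equation}\label{mono1}
\Phi(r)\leq\Phi(R)+\sigma(\Xi^2R^2+2\,\Xi R).
\end{equation}
If $M\leq\beta$ on $[r,R]$, then also
\begin{equation}\label{mono2}
D(r)\leq D(R)+2\beta\Big(1+2\log\frac Rr+\Xi R\Big).
\end{equation}
\end{lm}
\begin{proof}
Take $x=0$ and use \eqref{local}--\eqref{S} with $X(y)=\chi(|y|)y$, where $\chi$ approximates $1_{[0,r]}$. For a.e.\ $r$ we obtain
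$$r\Big(\frac12D-M\Big)'=r^{1-m}\int_{\partial B_r}(\partial_rv)^2-2M-r^{-m}\int_{B_r}y\cdot\nabla W\,d\mu\ \geq\ \frac{M^2}\sigma-2M-\Xi rM.$$
The inequality follows from Cauchy--Schwarz and $\int_{\partial B_r}\partial_rv=-\mu(B_r)$. Integration gives \eqref{mono2}. By \eqref{mean} we have $r\lambda'=2-M/\sigma$, whence
$$r\Phi'\geq\frac{(M-2\sigma)^2}\sigma-\Xi rM\geq-\frac\sigma4\,\Xi^2r^2-2\sigma\,\Xi r,$$
and \eqref{mono1} follows.
\end{proof}

The following result plays the role of the $\eta$-ellipticity theorem in Ginzburg--Landau theory \cite{LR,BBO}. It says that a solution lying at depth $\Lambda$ needs an energy of order $\Lambda$ in order to carry any appreciable mass.

\begin{thm}\label{small}
Given $L\geq1$, there exist $\delta,\Lambda_0,C>0$, depending only on $n$ and $L$, with the following property. Let $(\mu,W)$ be the pair of a stationary solution on a ball $B\supset B_2$, with $\mu(B)\leq1$ and
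\begin{equation}\label{H}
W\leq-\Lambda,\qquad|\nabla W|\leq L\Lambda\qquad\hbox{in }B_2
\end{equation}
for some $\Lambda\geq\Lambda_0$. If $\E(\mu)\leq\delta\Lambda$, then $\mu(B_1)\leq C\Lambda^2e^{-\Lambda/2}$.
\end{thm}
\begin{proof}
Fix $x\in B_1$ and use the notation of Lemma \ref{mono}. Let $r\leq1$ be such that $2^m\bar v(x,2r)\leq\Lambda/2$. By \eqref{far} and \eqref{H}, at each point of $B_r(x)$ either $f\leq e^{-\Lambda/4}$ or $\Gamma*\mu_{B_{2r}(x)}\geq\Lambda/4$. Hence $\mu(B_r(x))\leq|B_r|e^{-\Lambda/4}+4\Lambda^{-1}\E(\mu_{B_{2r}(x)})$, and Lemma \ref{loc} gives
\begin{equation}\label{J}
M(r)\leq|B_1|e^{-\Lambda/4}+C_1\frac{D(4r)}\Lambda,\qquad C_1=C_1(n).
\end{equation}
Choose first $r_0\in(0,\frac14)$ and then $\delta$ so that
$$\gamma:=3Lr_0+r_0^{-m}\delta\leq\min\Big\{\sigma,\frac1{2C_1}\Big\}.$$
In what follows $\Lambda$ is large in terms of $n$ and $L$.

\medskip
We claim that $M\leq1$ on $[1/\Lambda,r_0]$. Let $r$ belong to this interval, and suppose that $M\leq1$ on $[2r,r_0]$; this is no restriction if $2r>r_0$. By \eqref{mean} and $\mu(B)\leq 1$ we have $\bar v(x,2r)\leq\sigma^{-1}(\log\Lambda+r_0^{-m})$, so that \eqref{J} applies. If $4r\geq r_0$, then $D(4r)\leq r_0^{-m}\delta\Lambda\leq\gamma\Lambda$. Otherwise \eqref{mono2} gives
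$$D(4r)\leq r_0^{-m}\delta\Lambda+2(1+2\log\Lambda+L\Lambda r_0)\leq\gamma\Lambda.$$
In both cases $M(r)\leq1$ by \eqref{J}, and the claim follows by induction on dyadic intervals.

\medskip
The same two estimates now yield $D(1/\Lambda)\leq\sigma\Lambda$ and $\lambda(1/\Lambda)\leq-\Lambda+C\log\Lambda$. Thus $\Phi(1/\Lambda)\leq-\frac32\sigma\Lambda+C\log\Lambda$. By \eqref{mono1} with $R=1/\Lambda$ we get $\Phi(r)\leq-\sigma\Lambda$, and hence
$$\lambda(r)\leq-\frac\Lambda2+\frac{M(r)}{2\sigma}\qquad\hbox{for all }r\leq\frac1\Lambda.$$
For a.e.\ $x\in B_1$ we may take $r=(\Lambda^2+f^*(x))^{-1/2}$. Then \eqref{max} gives
$$\log f(x)+2\log r\leq\lambda(r)+\frac1{2\sigma}\leq-\frac\Lambda2+\frac1\sigma,$$
that is,
$$f\leq Ce^{-\Lambda/2}(\Lambda^2+f^*)\quad\hbox{a.e.\ in }B_1.$$
Since $\log^+f\leq v$ in $B_2$, the $L\log L$ estimate for the maximal function \cite{Ste} shows that
$$\int_{B_1}f^*\leq C\Big(1+\int_{B_2}f\log^+f\Big)\leq C(1+\E(\mu))\leq C\Lambda.$$
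We conclude by integrating the previous inequality over $B_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{General regularity result}\label{sec:general}

We now remove the assumption on the energy.

\begin{proof}[Proof of Theorem \ref{main1}]
The problem is invariant under $u\mapsto u(x_0+r\,\cdot)+2\log r$. By scaling and covering, it is enough to prove the following. Let $u$ be stationary near $\overline{B_4}$, with $|\nabla\log h|\leq1$, and let $(\mu,W)$ be its pair on $B_4$. If $\epsilon:=\mu(B_4)$ is small, then $f\leq C\epsilon$ in $B_{1/8}$. Indeed $u$, being superharmonic, is then locally bounded there, and so of class $C^2$.

By \eqref{Wup} we have $W\leq\log\epsilon+C$ in $B_3$. Since $W$ differs from the harmonic function $H+\log h(0)$ by at most $4$, Harnack's inequality and the gradient estimate show that \eqref{H} holds with $L=L(n)$ and
\begin{equation}\label{Lam}
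\Lambda:=\inf_{B_2}(-W)\geq\log\frac1\epsilon-C.
\end{equation}
Let $\delta=\delta(n)$ be given by Theorem \ref{small}. We shall choose a small $\eta>0$ and a large $K$, both depending only on $n$, and then take $\epsilon\leq\eta$ small in terms of them. Constants $C$ and $c_0$ depend only on $n$, and not on $\eta$ or $K$.

For $x\in B_1$ define
$$r(x)=\sup\{r>0:\ M(x,r)\geq\eta\},$$
with $r(x)=0$ if this set is empty, and let $G=\{x\in B_1:r(x)=0\}$. We have $r(x)\leq\tau:=(\epsilon/\eta)^{1/m}$, which is small. If $x\notin G$, then
\begin{equation}\label{stop}
M(x,r(x))=\eta,\qquad M(x,r)\leq\eta\quad\hbox{for all }r\geq r(x).
\end{equation}

\medskip\noindent\underline{\bf Step 1}: the set $G$.

\medskip\noindent
For a.e.\ $x\in G$, apply \eqref{max} with $\rho=(1+f^*(x))^{-1/2}$, and then \eqref{mean}. This gives $v(x)\leq C+\frac\eta{2\sigma}\log(1+f^*(x))$. If $\eta\leq\sigma/(2n)$, it follows that $e^{2nv}\leq C(1+f^*)^{1/2}$ a.e.\ in $G$. By the weak $(1,1)$ estimate for $f^*$ we obtain $\int_Ge^{2nv}\leq C$. Since $f\leq e^{v-\Lambda}$, we get
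\begin{equation}\label{good}
\|f\|_{L^{2n}(G)}\leq C,\qquad\int_Gv\,d\mu\leq C.
\end{equation}

\medskip\noindent\underline{\bf Step 2}: if $x\in B_1\setminus G$ and $r=r(x)$, then
\begin{equation}\label{bad}
\E(\mu_{B_{10r}(x)})\geq\delta\,r^m\ell,\qquad\ell:=\Lambda+\log\frac1r.
\end{equation}

\medskip\noindent
Let $(\tilde\mu,\tilde W)$ be the pair of $u(x+r\,\cdot)+2\log r$ on $B_{10}$. By \eqref{stop}, $\tilde\mu(B_1)=\eta$ and $\tilde\mu(B_{10})\leq10^m\eta\leq1$. Moreover $\E(\tilde\mu)=r^{-m}\E(\mu_{B_{10r}(x)})$, and
$$\tilde W(y)=W(x+ry)+v_1(x+ry)+2\log r,\qquad v_1=\Gamma*\mu_{\R^n\setminus B_{10r}(x)}.$$
In $B_{2r}(x)$ we have $v_1\leq C\eta\log\frac1r$ by \eqref{mean}, \eqref{far} and \eqref{stop}. Summing over dyadic annuli, we also have $r|\nabla v_1|\leq C\eta$ there. For small $\eta$ it follows that $\tilde W\leq-\ell$ and $|\nabla\tilde W|\leq rL\Lambda+1\leq L\ell$ in $B_2$. If \eqref{bad} were false, Theorem \ref{small} would give $\eta\leq C\ell^2e^{-\ell/2}$. By \eqref{Lam} this is impossible for small $\epsilon$.

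\medskip\noindent\underline{\bf Step 3}: construction of a barrier.

\medskip\noindent
By Vitali's lemma there are disjoint balls $B^i=B_{r_i}(x_i)$, with $x_i\in B_1\setminus G$ and $r_i=r(x_i)$, such that the enlarged balls $5B^i$ cover $B_1\setminus G$. Since $\int v\,d\mu<\infty$, by \eqref{good} we can retain only finitely many of them and still have
\begin{equation}\label{rest}
\int_{B_1\setminus\bigcup_i5B^i}v\,d\mu\leq C.
\end{equation}
All sums below run over this finite family. Set $\rho_i(x)=r_i+|x-x_i|$. For every $x\in\R^n$ and $s>0$,
\begin{equation}\label{pack}
\sum_{i:\ \rho_i(x)\leq s}r_i^m\leq\min\{(2s)^m,\tau^m\}.
\end{equation}
Indeed, the balls involved are disjoint, have mass $\eta r_i^m$, and lie in $B_s(x)$. If $x_j$ is the center of one of them, then $\mu(B_s(x))\leq\mu(B_{2s}(x_j))\leq\eta(2s)^m$ by \eqref{stop}, while $\mu(B_s(x))\leq\epsilon=\eta\tau^m$.

Consider the gradient fields
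$$Y_i(x)=\frac{r_i^m\,(x-x_i)}{(r_i^2+|x-x_i|^2)^{m/2}},\qquad \nabla\psi=Y=\sum_iY_i,\qquad\psi(0)=0.$$
For every unit vector $e$, a direct computation gives
\begin{equation}\label{Ypos}
\frac12\dv Y_i-\langle DY_i\,e,e\rangle\geq\frac m2\Big(1+\frac{|x-x_i|^2}{r_i^2}\Big)^{-n/2}.
\end{equation}
Moreover $|Y_i|\leq Cr_i^m\rho_i^{1-m}$ and $|DY_i|\leq Cr_i^m\rho_i^{-m}$. Distinguishing whether or not $|x-y|\leq\frac12\min\{\rho_i(x),\rho_i(y)\}$, we deduce
$$|Y_i(x)-Y_i(y)|\leq C|x-y|^{\frac12}\,r_i^m\big(\rho_i(x)^{\frac12-m}+\rho_i(y)^{\frac12-m}\big).$$
Summing \eqref{pack} over dyadic values of $s$ gives $\sum_ir_i^m\rho_i(x)^{\frac12-m}\leq C\tau^{1/2}$. Therefore
$$\|Y\|_{C^{0,1/2}(\overline{B_4})}+\|\psi\|_{L^\infty(B_4)}\leq C\tau^{1/2}.$$
The barrier is the function
$$\varphi=K\psi-|x|^2\quad\hbox{on }\overline{B_4}.$$
For small $\epsilon$ we have $K|\psi|\leq\frac18$ and $\|\nabla\varphi\|_{C^{0,1/2}(\overline{B_4})}\leq C$. In particular,
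$$B_{1/2}\subset\{\varphi>-\tfrac12\}\subset\{\varphi>-\tfrac34\}\Subset B_1.$$

\medskip\noindent\underline{\bf Step 4}: the energy estimate
\begin{equation}\label{energy}
\E(\mu_{B_{1/2}})\leq C(1+\epsilon\Lambda).
\end{equation}

\medskip\noindent
Let $-\frac34\leq s<t\leq-\frac12$, and let $\vartheta$, $\zeta$ and $\mathcal R(s)$ be as in Lemma \ref{IMS}, so that $|\nabla\zeta|\leq C/\vartheta$. Put $\nu=\zeta\mu$, $w=\Gamma*\nu$, $\zeta_i=\zeta(x_i)$, and
$$\Sigma_1=\sum_i\E(\nu_{10B^i}),\qquad\Sigma_2=\sum_i\zeta_i^2\,r_i^m\log\frac1{r_i}.$$
Since $\zeta_i^2\leq2\min_{10B^i}\zeta^2+Cr_i^2\vartheta^{-2}$, estimates \eqref{bad} and \eqref{pack} yield
\begin{equation}\label{e1}
\Sigma_2\leq\frac2\delta\,\Sigma_1+C\tau^m\vartheta^{-2}.
\end{equation}
For $j=1,2$ we have $\zeta^j\leq C(\zeta_i^j+\vartheta^{-j}\rho_i^j)$. Summing over dyadic annuli around $x_i$ and using \eqref{stop}, we find
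\begin{equation}\label{e2}
\int\zeta^j\rho_i^{-m}\,d\mu\leq C\eta\Big(\zeta_i^j\log\frac1{r_i}+\vartheta^{-j}\Big).
\end{equation}

We first bound the total energy of $\nu$ by $\Sigma_1$. In $5B^i$ we have
$$w\leq\Gamma*\nu_{10B^i}+C\int\zeta\rho_i^{-m}d\mu,$$
and $\nu(5B^i)\leq C\eta r_i^m(\zeta_i+r_i/\vartheta)$. By \eqref{e2} with $j=1$,
$$\int_{5B^i}w\,d\nu\leq\E(\nu_{10B^i})+C\eta^2r_i^m\Big(\zeta_i^2\log\frac1{r_i}+\vartheta^{-2}\Big).$$
We sum over $i$ and use \eqref{rest} and \eqref{e1}. For small $\eta$ this gives
\begin{equation}\label{e3}
\E(\nu)\leq2\Sigma_1+C\vartheta^{-2}.
\end{equation}

Next we use \eqref{S} with $X=\zeta^2\nabla\varphi$. By \eqref{local}, \eqref{Ypos} and Lemma \ref{loc},
$$Q_\nu(Y_i)\geq\frac m2\,401^{-n/2}\int_{20B^i}|\nabla w|^2\geq c_0\,\E(\nu_{10B^i}).$$
Together with \eqref{IMS1}, \eqref{linear} and \eqref{e3}, this gives
\begin{align*}
Q_\mu(X)&\geq c_0K\Sigma_1-m\,\E(\nu)-C\vartheta^{-1}\mathcal R(s)\\
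&\geq(c_0K-2m)\Sigma_1-C\vartheta^{-2}(1+\mathcal R(s)).
\end{align*}
On the other hand, $\dv X\leq K\zeta^2\dv Y+C/\vartheta$ and $|X\cdot\nabla W|\leq C\Lambda$. By \eqref{e2} with $j=2$ and by \eqref{e1}, for small $\epsilon$ we have
$$\int(\dv X+X\cdot\nabla W)\,d\mu\leq\frac{C_2K\eta}\delta\,\Sigma_1+C\vartheta^{-2}+C\epsilon\Lambda,\qquad C_2=C_2(n).$$
We now require $C_2\eta/\delta\leq c_0/2$ and set $K=8m/c_0$. Comparing the two sides of \eqref{S}, we obtain
$$2m\,\Sigma_1\leq C\vartheta^{-2}\big(1+\epsilon\Lambda+\mathcal R(s)\big).$$
By \eqref{e3}, condition \eqref{IMS2} holds with $\beta=1+\epsilon\Lambda$, and Lemma \ref{IMS} gives \eqref{energy}.

\medskip\noindent\underline{\bf Step 5}: conclusion.

\medskip\noindent
Suppose that $x\in B_{1/4}\setminus G$, and let $r$ and $\ell$ be as in Step 2. The potential of $\mu_{\R^n\setminus B_{1/2}}$ has gradient at most $C\epsilon$ in $B_{1/8}(x)$. Hence \eqref{energy} gives $D(1/8)\leq C(1+\epsilon\Lambda)$, where $D$ is centered at $x$. By \eqref{bad}, Lemma \ref{loc}, \eqref{stop} and \eqref{mono2},
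$$\delta\ell\leq CD(20r)\leq C(1+\epsilon\Lambda)+C\eta\ell .$$
Since $\ell\geq\Lambda$, this is absurd if $\eta$, and then $\epsilon$, are small enough. Hence $B_{1/4}\subset G$. By \eqref{good}, $f$ is bounded in $L^{2n}(B_{1/4})$, so that $v\leq C$ in $B_{1/8}$. Finally, $f\leq Ce^{-\Lambda}\leq C\epsilon$ in $B_{1/8}$ by \eqref{Lam}.
\end{proof}

For an $L^1$ function $f$ one has $r^{2-n}\int_{B_r(x)}f\to0$ as $r\to0$ at $\HH^{n-2}$-a.e.\ point $x$. We therefore obtain the following extension of \cite{DaL} to all dimensions.

\begin{cor}\label{partial}
Every stationary solution of \eqref{eq} is of class $C^2$ outside a relatively closed set of zero $\HH^{n-2}$ measure.
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of the blow-up set}\label{sec:blow}

Let $u_k$ be as in Theorem \ref{main2}, and set $\mu_k=h_ke^{u_k}dx$. After a diagonal extraction we may assume that $\mu_k\rightharpoonup\mu$, and that $\operatorname{ess\,sup}_Bu_k$ and $\E((\mu_k)_B)$ have limits in $[-\infty,+\infty]$ for every ball $B\Subset\Omega$ with rational center and radius. Further extractions then change neither $\mathcal S$ nor the set
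$$Z=\big\{p\in\Omega:\ \E((\mu_k)_{B_r(p)})\to+\infty\ \hbox{ for all small }r>0\big\}.$$
Both sets are closed in $\Omega$, and $Z\subset\mathcal S$. The energy of $\mu_k$ is bounded near each point outside $Z$. The next result is an analogue of White's theorem \cite{Whi} on the area blow-up set of a sequence of minimal varieties.

\begin{thm}\label{maxpr}
If $\psi\in C^2$ and $\psi|_Z$ has a local maximum at $p$, then \eqref{MP} holds. If $u_k-c_k$ is bounded in $L^1_{loc}(\Omega)$ for some constants $c_k$, then $\tr_mD^2\psi(p)\leq0$.
\end{thm}
\begin{proof}
Let $\kappa>n/\dist(p,\partial\Omega)$, and choose $n/\kappa<R'<R<\dist(p,\partial\Omega)$. Consider the pair of $u_k$ on $B=B_R(p)$. In this proof we denote it simply by $(\mu,W)$, and constants do not depend on $k$. By \eqref{Wup}, $W$ and $H$ are bounded above in $B_{R'}(p)$, say by $C$. The gradient estimate for the positive harmonic function $C-H$ shows that
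\begin{equation}\label{kappa}
|\nabla W|\leq\kappa|W|+C\quad\hbox{in a fixed ball }U\subset B_{R'}(p)\hbox{ centered at }p.
\end{equation}
The potentials $v$ are bounded in $L^1(B)$. So, if $u_k-c_k$ is bounded in $L^1_{loc}$, then $\nabla H$ is locally bounded and \eqref{kappa} holds with $\kappa=0$. It is thus enough to deduce from \eqref{kappa} that $\tr_mD^2\psi(p)\leq2\kappa|\nabla\psi(p)|$.

\medskip
Suppose this is false. Let $P$ be the second order Taylor polynomial of $\psi-\psi(p)$ at $p$, minus a small multiple of $|x-p|^2$. After shrinking $U$ we have $P<0$ on $Z\cap U\setminus\{p\}$. Set $\varphi=P-A|x-p|^4$, with $A$ so large that $\{\varphi\geq-1\}\subset U$. We may assume that
$$\gamma:=\frac12\tr_mD^2\varphi(p)-\kappa|\nabla\varphi(p)|>0.$$
Fix $\rho>0$ such that in $B_\rho(p)$
$$\frac m2\|D^2\varphi-D^2\varphi(p)\|\leq\frac\gamma4,\qquad\kappa|\nabla\varphi-\nabla\varphi(p)|\leq\frac\gamma4.$$
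Then fix $\tau\in(0,\frac12)$ such that the compact set $\mathcal K=\{\varphi\geq-2\tau\}\setminus B_\rho(p)$ does not meet $Z$. The energy is bounded near each point of $\mathcal K$ and the total mass is bounded, so
\begin{equation}\label{Kb}
\int_{\mathcal K}v\,d\mu\leq C.
\end{equation}

Let $-2\tau\leq s<t\leq-\tau$, and let $\vartheta$, $\zeta$ and $\mathcal R(s)$ be as in Lemma \ref{IMS}. Set $\nu=\zeta\mu$ and $X=\zeta^2\nabla\varphi$. In \eqref{pair}, the pairs with a point in $\mathcal K$ give a bounded contribution by \eqref{Kb}. Hence, by \eqref{linear},
$$Q_\nu(\nabla\varphi)\geq Q_\nu(D^2\varphi(p)x)-\frac\gamma4\E(\nu)-C\geq\Big(\frac12\tr_mD^2\varphi(p)-\frac\gamma4\Big)\E(\nu)-C.$$
In $U$ we have $W\leq C$ and $-W=v-\log f$, so that $|W|f\leq(C+v)f+1$. By \eqref{kappa} and \eqref{Kb},
$$\int(\dv X+X\cdot\nabla W)\,d\mu\leq\frac C\vartheta+\Big(\kappa|\nabla\varphi(p)|+\frac\gamma4\Big)\int\zeta^2v\,d\mu.$$
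Combining these two estimates with \eqref{S} and \eqref{IMS1}, we get
$$\frac\gamma2\,\E(\nu)\leq C\vartheta^{-2}(1+\mathcal R(s)).$$
By Lemma \ref{IMS} the energy of $\mu_{\{\varphi>-\tau\}}$ is bounded independently of $k$. Since $\varphi(p)=0$, this contradicts $p\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $r<\min\{a/b,\dist(p,\partial\Omega)\}$. If $\mu(\overline{B_r(p)})<\epsilon_0r^m$, then Theorem \ref{main1} applies to $u_k$ in $B_r(p)$ for large $k$, and $p\notin\mathcal S$. This proves the second inequality in \eqref{dens}. The density theorem \cite[2.10.19]{Fed} then gives
\begin{equation}\label{HS}
\HH^m(A)\leq C\mu(A)\quad\hbox{for all Borel sets }A\subset\mathcal S.
\end{equation}
In particular $\mathcal S$ has zero $\HH^{n-1}$ measure, so that $\Omega\setminus\mathcal S$ is connected. On this set $u_k$ is locally bounded above. By Harnack's inequality and elliptic estimates, a subsequence either converges in $C^1_{loc}(\Omega\setminus\mathcal S)$ or tends to $-\infty$ locally uniformly there. In the latter case, the support of $\mu$ is contained in $\mathcal S$, and equals it by \eqref{dens}.

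\medskip
Let $p\notin Z$, and consider the pairs of $u_k$ on a small ball $B$ around $p$. By \eqref{Wup} we have $\log^+f_k\leq v_k+C$ in $\frac12B$, so that $\int_{\frac12B}f_k\log^+f_k$ is bounded. Hence $\mu$ is absolutely continuous in $\Omega\setminus Z$. Since $\mathcal S$ is Lebesgue negligible, $\mu(\mathcal S\setminus Z)=0$. By \eqref{HS} we get $\HH^m(\mathcal S\setminus Z)=0$. In case (ii) we even get $\mu=0$ in $\Omega\setminus Z$, that is, $\mathcal S=Z$.

All the remaining assertions now follow from Theorem \ref{maxpr} and from Lemma \ref{ABP} in the appendix, applied to $Z$.
\end{proof}

\begin{oss}
Let $w_k\in C^2(\Omega)\cap C(\overline\Omega)$ solve $-\Delta w_k=\lambda_kh_ke^{w_k}$ with $w_k=0$ on $\partial\Omega$, where $\lambda_k\to0^+$, $\lambda_k\int_\Omega e^{w_k}\leq C$, and $h_k$ is as in \eqref{seq}. Then $w_k$ is bounded in $L^1(\Omega)$. So $u_k=w_k+\log\lambda_k$ falls under case {\rm(ii)}, and $\mathcal S$ is minimal. Testing with $\psi=|x|^2$ shows that $\mathcal S$ is either empty or accumulates at $\partial\Omega$. Purely interior blow-up, which is the typical planar behavior, is therefore impossible for $n\geq3$.
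\end{oss}

\begin{oss}
Stationarity cannot be dropped from Theorem \ref{main2}. For $0\leq t<1$ the functions
$$u_t(x)=\log\frac{2(1-t^2)}{(|x|-tx_3)^2}$$
are weak $W^{1,2}_{loc}$ solutions of $-\Delta u=e^u$ in $\R^3$, with $\int_{B_R}e^{u_t}=8\pi R$. As $t\to1$ they concentrate on a half-line, and \eqref{MP} fails at its endpoint.
\end{oss}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Failure of quantization}\label{sec:fail}

We look for solutions in $\R^2\times\R$ that are periodic in the last variable and bifurcate from the planar bubble $U_*(r)=\log\frac8{(1+r^2)^2}$. The scheme is that of Dancer \cite{Dan} for decaying ground states. The new feature is that the slope at infinity, which measures the mass, is allowed to move along the branch.

\begin{proof}[Proof of Theorem \ref{main3}]
Write $(x',z)\in\R^2\times\mathbb T$, with $\mathbb T=\R/2\pi\mathbb Z$ and $r=|x'|$. Let $\Delta'$ be the Laplacian in $x'$, and let $\langle\cdot\rangle$ denote the average in $z$. For $j=0,2$, let $\mathcal X^j$ be the space of functions in $H^j(\R^2\times\mathbb T)$ that are radial in $x'$, even in $z$, and have zero average in $z$. Functions in $\mathcal X^2$ are bounded and continuous.

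Given a small $w\in\mathcal X^2$, set $A_w=\langle e^w\rangle$. We solve the radial problem $-\Delta'V=A_we^V$, $V(0)=\log8$, in the form
$$V(r)=\log8-\int_0^rs\log\frac rs\;A_w(s)\,e^{V(s)}\,ds .$$
We look for $V=U_*+\phi$, with $\phi$ in the Banach space of continuous functions normed by $\|\phi\|=\sup|\phi|/\log(2+r)$. For $\|\phi\|<\frac12$ we have $e^V\leq C(2+r)^{-7/2}$. Moreover
$$\log\frac rs\leq C(1+|\log s|)\log(2+r),$$
so that the right hand side is a smooth function of $(w,\phi)$ with values in $U_*$ plus this space. At $(0,0)$ the linearization of the equation in $\phi$ is the identity plus a Volterra operator. In the weighted norm, its kernel is dominated by the integrable function $Cs(1+|\log s|)\log(2+s)e^{U_*(s)}$, so the linearization is invertible. By the implicit function theorem there is a solution $V_w$ that depends smoothly on $w$, with $V_0=U_*$.

\medskip
Consider the smooth map
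$$F(\omega,w)=\Delta'w+\omega^2w_{zz}+e^{V_w}(e^w-A_w)\in\mathcal X^0,\qquad\omega>0.$$
If $F(\omega,w)=0$, then $U(x',z)=V_w(|x'|)+w(x',\omega z)$ is a smooth solution of $-\Delta U=e^U$ in $\R^3$. We have $F(\omega,0)=0$. The operator
$$D_wF(\omega,0)=\Delta'+\omega^2\partial_{zz}+e^{U_*}$$
is self-adjoint on $\mathcal X^0$ with domain $\mathcal X^2$. It is Fredholm of index zero, being a compact perturbation of an isomorphism.

A negative potential in the plane always has a bound state. Thus $-\Delta'-e^{U_*}$ has a lowest eigenvalue $-\omega_0^2<0$, which is simple with a radial eigenfunction $\phi_0$. Expanding in Fourier series, we see that the kernel of $D_wF(\omega_0,0)$ is spanned by $w_0=\phi_0\cos z$. Moreover $\partial_\omega D_wF(\omega_0,0)w_0=-2\omega_0w_0$ is not in its range. The theorem of Crandall and Rabinowitz \cite{CR} provides a continuous curve of zeros $(\omega,w)$ of $F$ through $(\omega_0,0)$, with $w\neq0$ except at that point.

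\medskip
The mass per unit length $\theta=\int_{\R^2}A_we^{V_w}dx'$ is continuous along the curve, and equals $8\pi$ at $w=0$. We have $rV_w'\to-\theta/2\pi$ and $r^2e^{V_w}\to0$ as $r\to\infty$. Since $\nabla w\in L^2$, we also have $R\int_{|x'|=R}\langle|\nabla w|^2\rangle\to0$ along a sequence $R\to\infty$. Multiply the equation by $x'\cdot\nabla_{x'}U$, integrate over $\{|x'|<R\}$, and average over a period. In the limit we obtain
$$\frac{\theta^2}{4\pi}+\omega^2\int_{\R^2}\langle w_z^2\rangle\,dx'=2\theta .$$
If $w\neq0$ then $w_z\not\equiv0$, and so $\theta<8\pi$. By continuity, $\theta$ takes all the values in some interval $(\theta_0,8\pi)$. The functions $u_k(x)=U(kx_1,kx_2,kx_3)+2\log k$ have the required properties, since $U$ is periodic in $z$ and $e^U\leq C(2+|x'|)^{-7/2}$.
\end{proof}

\begin{oss}
Our argument does not give the optimal lower bound for the density of $\mu$ along $\mathcal S$. By analogy with \cite{BM}, it is natural to ask whether the density with respect to $\HH^{n-2}$ is at least $4\pi$ at almost every point of $\mathcal S$. We also leave open whether $\mu$ can charge $\mathcal S$ in case {\rm(i)} of Theorem \ref{main2}. The proof shows that it cannot when $u_k$ is bounded in $W^{1,2}_{loc}(\Omega)$, since then $Z=\emptyset$ by Lemma \ref{loc}.
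\end{oss}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}

We prove here the rectifiability criterion used in Section \ref{sec:blow}. The argument is of Alexandrov--Bakelman--Pucci type. Closely related ideas were applied to varifolds by Santilli \cite{San}.

\begin{lm}\label{ABP}
Let $Z$ be closed in $\Omega$, and assume that \eqref{MP} holds whenever $\psi\in C^2$ and $\psi|_Z$ has a local maximum at $p$. Then, for all $p\in Z$ and $r<\frac14\dist(p,\partial\Omega)$, the set $Z\cap B_{2r}(p)$ contains a countably $m$-rectifiable set of $\HH^m$ measure at least $c(n)r^m$. If $\HH^m(Z)<\infty$, then $Z$ is countably $m$-rectifiable, up to an $\HH^m$-negligible set.
\end{lm}
\begin{proof}
Consider the convex function
$$g(y)=\max\Big\{x\cdot y-\frac12|x|^2:\ x\in Z\cap\overline{B_{3r}(p)}\Big\}.$$
Let $A$ be the set of points of $B_r(p)$ at which $g$ is twice differentiable in the sense of Alexandrov. It has full measure, and $\nabla g|_A$ is differentiable relative to $A$ at each point. For $y\in A$ the maximum is attained at $x=\nabla g(y)$, the point of $Z$ nearest to $y$. Hence $|x-y|<r$ and $x\in Z\cap B_{2r}(p)$.

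Let $\gamma_1\geq\dots\geq\gamma_n\geq0$ be the eigenvalues of $D^2g(y)$, and let $N=D^2g(y)+\epsilon I$ with $\epsilon>0$. For $x'\in Z$ near $x$ and $\xi=N^{-1}(x'-x)$, we have
$$x'\cdot(y+\xi)-\frac12|x'|^2\leq g(y+\xi)\leq g(y)+x\cdot\xi+\frac12\,\xi\cdot N\xi.$$
This means that
$$\psi(x')=-\frac12|x'-y|^2+\frac12(x'-x)\cdot N^{-1}(x'-x)$$
has a local maximum on $Z$ at $x$. Since $|\nabla\psi(x)|<r$ and $\dist(x,\partial\Omega)\geq2r$, inequality \eqref{MP} gives
$$\sum_{j=1}^m\Big(\frac1{\gamma_j+\epsilon}-1\Big)\leq n.$$
Letting $\epsilon\to0$ we get $\gamma_m\geq1/(2n)$. So the sum of the principal $m\times m$ minors of $D^2g$ is at least $(2n)^{-m}$ on $A$.

By Fubini's theorem there is an $m$-plane $\Pi$, parallel to a coordinate plane, such that
$$\int_{A\cap\Pi}\det D^2(g|_\Pi)\,d\HH^m\geq c(n)r^m.$$
The set $A\cap\Pi$ is a countable union of sets on which $\nabla g$ is Lipschitz. Hence $\Sigma=\nabla g(A\cap\Pi)\subset Z\cap B_{2r}(p)$ is countably $m$-rectifiable. Its projection along the directions of $\Pi$ is the image of $A\cap\Pi$ under the gradient of $g|_\Pi$. By convexity, this gradient is injective on the set where the Hessian of $g|_\Pi$ is nondegenerate. The area formula then gives $\HH^m(\Sigma)\geq c(n)r^m$.

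\medskip
If $\HH^m(Z)<\infty$, split $Z$ into a rectifiable part $Z_1$ and a purely unrectifiable part $Z_2$. By \cite[2.10.19]{Fed}, $Z_1$ has zero $m$-dimensional density at $\HH^m$-a.e.\ point of $Z_2$. By the first part of the proof, $Z_1$ has positive lower density at every point of $Z$. Therefore $\HH^m(Z_2)=0$.
\end{proof}

\end{document}
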